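\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,linkcolor={blue}]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem1}{Main Theorem 1}
\newtheorem*{maintheorem2}{Main Theorem 2}
\newtheorem*{corollary2}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\curv}{\operatorname{curv}}
\newcommand{\HH}{\mathrm{H}}

\begin{document}
\title{On a question of Avramov concerning ratios of Betti numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

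\begin{abstract}
Let $(R,\m,\kk)$ be a commutative noetherian local ring that is not regular. We prove that the ratio of consecutive Betti numbers of $\kk$ converges to the curvature of $\kk$. This answers a question of Avramov for the residue field of an arbitrary local ring. When $R$ is not a complete intersection, we also prove that the Betti numbers and the Bass numbers of every finitely generated module $M$, divided by the Betti numbers of $\kk$, converge. Both limits are positive if the map $\Ext_R(\kk,M)\to\Ext_R(\kk,M/\m M)$ is nonzero. The passage from $\kk$ to $M$ rests on a counting version of a recent argument of Ferraro on the Hopf algebra $\Ext_R(\kk,\kk)$. As an application, Avramov's question has an affirmative answer for quotients of syzygies of $\kk$, for nonzero powers of $\m$, and for integrally closed $\m$-primary ideals.
\end{abstract}
\maketitle

\section{Introduction}

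In what follows $(R,\m,\kk)$ denotes a commutative noetherian local ring, and $R$-modules are finitely generated. The Betti numbers and the Bass numbers of a module $M$ are
\[
\beta_n(M)=\dim_\kk\Ext^n_R(M,\kk)\quad\text{and}\quad\mu^n(M)=\dim_\kk\Ext^n_R(\kk,M),
\]
and its curvature is $\curv M=\limsup\beta_n(M)^{1/n}$.

The residue field has the largest curvature among all modules, and Avramov proved that $\curv\kk>1$ unless $R$ is a complete intersection, see \cite{Av84} and \cite[Section 8.2]{IFR}. He also proved that every nonzero quotient of a finite direct sum of syzygies of $\kk$ has the same curvature as $\kk$ \cite{extremal}. These results concern $n$th roots, and they say little about how one Betti number compares with the next. Avramov asked whether
\[
\lim_{n\to\infty}\frac{\beta_{n+1}(M)}{\beta_n(M)}
\]
exists when $M$ has infinite projective dimension, and whether Betti sequences are eventually nondecreasing, see \cite{problems} and \cite[Section 4.3]{IFR}. Earlier work in this direction includes the following.
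\begin{enumerate}
\item Over a complete intersection the limit exists and equals $1$ \cite[Section 9.2]{IFR}.
\item Monotonicity and termwise growth have been studied over rings with $\m^3=0$ \cite{Lescot}, over Golod rings \cite{Peeva}, and over rings of small codimension and generalized Golod rings \cite{Sun1,Sun2}.
\item For the topological analogue of the deviations of $R$, F\'elix, Halperin and Thomas obtained an asymptotic formula up to subexponential factors \cite{FHT}.
\end{enumerate}
See \cite{Kimura,Puth} for recent work on the growth of Betti numbers. To our knowledge, the existence of the limit over a general ring has been open even for $M=\kk$. The Poincar\'e series of $\kk$ need not be rational \cite{Anick}, so partial fractions are not available. Our first main result settles this case.

\begin{maintheorem1}[Theorem~\ref{thm:ratio}]
If $R$ is not regular, then
\[
\lim_{n\to\infty}\frac{\beta_{n+1}(\kk)}{\beta_n(\kk)}=\curv\kk.
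\]
\end{maintheorem1}

To pass to other modules we follow Ferraro \cite{Ferraro}. Let
\[
\varepsilon^n_M\colon\Ext^n_R(\kk,M)\longrightarrow\Ext^n_R(\kk,M/\m M)
\]
be induced by the canonical surjection. In his solution of a question of Takahashi on Gorenstein dimension, Ferraro observes that if $\varepsilon_M^n\ne0$, then multiplication by some nonzero class $\eta\in\Ext^n_R(\kk,\kk)$ factors through the cohomology of $M$. He then isolates a leading term, using the Hopf algebra structure of $\Ext_R(\kk,\kk)$, to show that multiplication by $\eta$ on bounded cohomology is nonzero unless $R$ is Gorenstein \cite[Lemma 3.2, Theorem 3.5]{Ferraro}.

We keep the factorization and count leading terms, which measures the rank of multiplication by $\eta$ on $\Ext_R(\kk,\kk)$, see Lemma~\ref{lem:density}. The same count applies to connecting homomorphisms, and so it gives information on all modules.

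\begin{maintheorem2}[Theorem~\ref{thm:modules}]
Assume that $R$ is not a complete intersection. For every $R$-module $M$ the limits
\[
\lim_{n\to\infty}\frac{\beta_n(M)}{\beta_n(\kk)}\quad\text{and}\quad\lim_{n\to\infty}\frac{\mu^n(M)}{\beta_n(\kk)}
\]
exist and are finite. If $\varepsilon^n_M\neq0$ for some $n$, then both are positive.
\end{maintheorem2}

Thus both of Avramov's questions have affirmative answers for every module whose Betti numbers are not $o(\beta_n(\kk))$. In particular, we obtain the following termwise form of the extremality theorem of \cite{extremal}.

\begin{corollary2}[Corollary~\ref{cor:classes}]
Assume that $R$ is not a complete intersection. Let $M$ be a nonzero quotient of a finite direct sum of syzygies of $\kk$, a nonzero module of the form $\m N$, or an integrally closed $\m$-primary ideal. Then $\beta_{n+1}(M)/\beta_n(M)$ and $\mu^{n+1}(M)/\mu^n(M)$ converge to $\curv\kk$. In particular, the Betti and Bass numbers of $M$ are eventually strictly increasing.
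\end{corollary2}

The proof of Main Theorem 1 also counts monomials in $\Ext_R(\kk,\kk)$. We show that a typical monomial of large degree has many factors, and that a fixed proportion of these can be traded for generators of the next degree. This smooths the Betti sequence.

Several ingredients are borrowed. Lemma~\ref{lem:cut} was suggested by Gerko's bound on the number of Tor-independent modules \cite{Gerko}. Lemma~\ref{lem:mapping}(2) is a form of the mapping theorem of F\'elix and Halperin \cite{FH}, brought to local algebra in \cite{Av84}, and we use it to count boundaries as in \cite{FHT}. Lemma~\ref{lem:next} adapts arguments on Gottlieb groups from \cite{FH,AH}. The extraction of binomial factors is a standard device in local limit theorems \cite{McDonald}.

Section~2 recalls acyclic closures, minimal models and the structure of $\Ext_R(\kk,\kk)$. Section~3 proves the estimates on Betti numbers and deviations, and deduces the results above.

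\section{Background and setup}

Unless stated otherwise, $R$ is not a complete intersection. Completion does not change Betti or Bass numbers, so in the proofs of the two main theorems we assume that $R$ is complete. Set
\[
b_n=\beta_n(\kk),\qquad P(t)=\sum b_nt^n,\qquad\gamma=\curv\kk,\qquad\rho=1/\gamma,\qquad u_n=b_n\rho^n,
\]
with $b_n=0$ for $n<0$. Then $0<\rho<1$ by \cite[Section 8.2]{IFR}. The letter $C$ stands for positive constants depending only on $R$.

\subsection*{Power series}
We write $[t^n]f$ for the $n$th coefficient of $f$, and $f\preccurlyeq g$ for coefficientwise inequality. The Hilbert series of a graded vector space $L$ is $L(t)$.

Suppose that $b_{n-1}/b_n\to\rho$, that $[t^n]f/b_n\to a$, and that $q$ has radius of convergence larger than $\rho$. Dominated convergence gives Schur's formula
\begin{equation}\label{eq:schur}
[t^n](qf)/b_n\longrightarrow a\,q(\rho).
\end{equation}

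\subsection*{Acyclic closures}
Let $F=R\langle X\rangle$ be an acyclic closure of $\kk$. The number $d_i$ of variables of degree $i$ is the $i$th deviation of $R$, and we set $\lambda_i=d_i\rho^i$. One has $\partial F\subseteq\m F$ by \cite[Theorem 6.3.5]{IFR}, so
\begin{equation}\label{eq:product}
P(t)=\prod_{i\text{ odd}}(1+t^i)^{d_i}\prod_{i\text{ even}}(1-t^i)^{-d_i}.
\end{equation}
Since $d_1,d_2\ge1$, the sequence $b_n$ is nondecreasing.

Set $e=d_1$, and let $K=R\langle X_1\rangle$ be the Koszul complex. By a lemma of Serre \cite[Lemma 4.1.6]{IFR}, the DG ideal
\[
J=\bigoplus_j\m^{s-j}K_j\subseteq K
\]
is acyclic for all large $s$. We fix such an $s$ with $s\geq e+1$.

Given $n\ge2$, set $A=R\langle X_{<n}\rangle$. Then $\HH_0(A)=\kk$ and $\HH_i(A)=0$ for $0<i<n-1$. The DG $A$-modules we consider are bounded below and degreewise finitely generated over $R$, and $h_L(t)$ denotes the Hilbert series of $\HH(L)$. If $N$ is semifree over $A$, let $r_N(t)$ be the generating series of a basis. Filtering $N$ by the degrees of its basis elements gives
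\begin{equation}\label{eq:tensor}
h_{L\otimes_AN}\preccurlyeq h_L\,r_N.
\end{equation}
The DG $A$-module $F$ is semifree on the monomials in $X_{\ge n}$. We write $r_F=w(t)=\sum w_it^i$, and we let $F^{\le r}$ be the DG submodule spanned by the basis elements of degree at most $r$. If $N$ is semifree and $\partial N\subseteq\m N$, then $r_N=h_{N\otimes_A\kk}=h_{N\otimes_AF}$, whence
\begin{equation}\label{eq:minimal}
r_N\preccurlyeq h_N\,w.
\end{equation}

\subsection*{Minimal models}
Let $Q\to R$ be a minimal Cohen presentation, $K^Q$ the Koszul complex of $Q$, and $Q[Y]\to R$ a minimal model, see \cite[Section 7.2]{IFR}. Set $B=\kk\otimes_QQ[Y]$ and $V=\kk Y$. Then $B$ is the free strictly graded-commutative algebra on $V$, one has $\partial V\subseteq(V)^2$, and $\dim V_i=d_{i+1}$ for $i\ge1$ by \cite[Theorem 7.2.6]{IFR}. There are quasi-isomorphisms of augmented DG algebras
\begin{equation}\label{eq:zigzag}
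K/J\longleftarrow K\longleftarrow K^Q\otimes_QQ[Y]\longrightarrow B.
\end{equation}
Hence $\HH_i(B)=0$ for $i>e$, and $\Tor^B(\kk,\kk)$ has Hilbert series $P(t)/(1+t)^e$.

We place $V^*_i=\Hom_\kk(V_i,\kk)$ in degree $i$, and write $\perp$ for annihilators. For a graded subspace $Z\subseteq V^*$, define $W_i\subseteq V_i$ and $\overline Z_i\subseteq V_i^*$ by induction on $i$:
\[
W_i=\{y\in V_i:\partial y\text{ lies in the ideal generated by the }\overline Z_j^{\perp}\text{ with }j<i\},\qquad\overline Z_i=Z_i+W_i^\perp.
\]
Then $(\overline Z^\perp)$ is a DG ideal. The quotient $B_Z=B/(\overline Z^\perp)$ is free on $V/\overline Z^\perp$, and the elements of $W_i$ become cycles in it. The space $W_i$ depends only on $Z_{<i}$, and $W_i^\perp=(\overline{Z_{<i}})_i$.

\subsection*{The Hopf algebra structure of Ext}
The algebra $\E=\Ext_R(\kk,\kk)$ is the enveloping algebra of the homotopy Lie algebra of $R$, which has dimension $d_i$ in degree $i$ \cite[Theorem 10.2.1]{IFR}. Fix a homogeneous basis $\xi_1,\xi_2,\dots$ of this Lie algebra. A finitely supported sequence $a=(a_i)$ of nonnegative integers is \emph{admissible} if $a_i\le1$ whenever $|\xi_i|$ is odd.

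The ordered monomials $\xi^a$ with $a$ admissible form a basis of $\E$. The length of $\xi^a$ is $\sum a_i$. Modulo monomials of length less than $\sum(a_i+a'_i)$, the product $\xi^a\xi^{a'}$ equals $\pm\xi^{a+a'}$ if $a+a'$ is admissible, and is zero otherwise.

\section{Main Results}

We first prove that the sequence $u_n$ cannot rise or fall quickly.

\begin{lemma}\label{lem:iterate}
Let $g$ be a positive nondecreasing function on $[x_0,x_1]$. If $g(x)\le c\,(y-x)^{-1}g(y)^{1-1/s}$ whenever $x<y$, then $g(x_0)\le(2^sc/(x_1-x_0))^s$.
\end{lemma}

\begin{proof}
Set $\delta=x_1-x_0$ and $y_i=x_1-2^{-i}\delta$. Then
\[
\log g(y_i)\le\log(2^{i+1}c/\delta)+(1-1/s)\log g(y_{i+1}).
\]
The numbers $\log g(y_i)$ are bounded, so iteration gives $\log g(x_0)\le s\log(c/\delta)+s^2\log2$.
\end{proof}

\begin{lemma}\label{lem:cut}
Let $n\ge2$ and $1\le r\le\infty$. Set $G=F^{\le r}$ and $f(t)=\sum_{i\le r}w_it^i$. For every integer $a\ge0$ and $0<t\le1$ one has
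\[
\Big(\sum_{a\le i<a+n/s,\ i\le r}w_it^i\Big)^s\le s\,h_G(t)\,f(t)^{s-1}.
\]
\end{lemma}

\begin{proof}
We may assume $a\le r$. Set $G'=F^{\le a-1}$ and $G''=G/G'$. The off-diagonal part of the differential of $G$ is a morphism $\zeta\colon G''\to\Sigma G'$ with fiber $G$ and with image in $\m\Sigma G'$. Taking tensor products over $A$, set
\[
N_j=(\Sigma G')^{\otimes j}\otimes(G'')^{\otimes(s-j)}.
\]
Applying $\zeta$ to one factor at a time gives morphisms $N_0\to N_1\to\dots\to N_s$. Their composite has image in $\m^sN_s\subseteq JN_s$. As $N_s$ is semifree over $K$, the complex $JN_s\cong J\otimes_KN_s$ is acyclic. So the composite is zero in homology.

The kernel of $\HH(N_j)\to\HH(N_{j+1})$ is a quotient of the homology of $(\Sigma G')^{\otimes j}\otimes G\otimes(G'')^{\otimes(s-j-1)}$. Therefore \eqref{eq:tensor} gives $h_{N_0}(t)\le s\,h_G(t)f(t)^{s-1}$.

On the other hand, the kernel of $A\to\kk$ has no homology below degree $n-1$, and $N_0$ is generated in degrees at least $sa$. Hence $\HH_i(N_0)\to\HH_i(\kk\otimes_AN_0)$ is surjective for $i<sa+n$. Since $\kk\otimes_AN_0$ has zero differential, $h_{N_0}(t)$ is at least the left side of the asserted inequality.
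\end{proof}

\begin{lemma}\label{lem:bounds}
For all $r,j\geq0$ and $n\geq2$ the following hold.
\begin{enumerate}
\item $u_{r+j}\le Cu_ru_j$ and $u_r\ge1/C$.
\item $u_{r-j}\le C(j+1)^su_r$.
\item $\sum_{n\le i\le3n}\lambda_i\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) and (2) we may assume $r\ge1$. Take $A=K$, so that $b_i=\sum_l\binom el w_{i-l}$, and set $G=F^{\le r}$. In degrees below $r$ the homology of $G$ is that of $F$, and $G$ vanishes above degree $r+e$. By \eqref{eq:tensor} with $L=K$,
\begin{equation}\label{eq:edge}
\sum_{i\ge r}\dim\HH_i(G)\le C(w_{r-e}+\dots+w_r)\le Cb_r.
\end{equation}

(1) The homology of $F/G$ lies in degrees $r+1,\dots,r+e+1$, and has dimension at most $Cb_r$ by \eqref{eq:edge}. Applying \eqref{eq:minimal} to $F/G$ gives $w_{r+1+j}\le Cb_rb_j$. As $b$ is nondecreasing, it follows that $w_i\le Cb_rb_j$ for all $i\le r+j$, and so $b_{r+j}\le Cb_rb_j$. Thus the sequence $Cb_r$ is submultiplicative, and Fekete's lemma gives $Cb_r\ge\gamma^r$.

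(2) For $\rho\le t\le1$, part (1) and \eqref{eq:edge} give $h_G(t)\le Cb_rt^r$. For $1\le x\le\gamma$ set
\[
g(x)=\sum_{j=0}^r\frac{w_{r-j}}{b_r}x^j,
\]
and let $m(x)$ be the largest term of this sum. Lemma~\ref{lem:cut} with $t=1/x$ yields $m(x)^s\le Cg(x)^{s-1}$. Hence, for $x<y$,
\[
g(x)\le\frac{m(y)}{1-x/y}\le\frac C{y-x}\,g(y)^{1-1/s}.
\]
By Lemma~\ref{lem:iterate}, $g(x)\le C(\gamma-x)^{-s}$. Taking $x=\gamma^{j/(j+1)}$ gives $w_{r-j}\le C(j+1)^s\rho^jb_r$, and (2) follows.

(3) Take $A=R\langle X_{<n}\rangle$ and $G=F$, so that $h_G=1$. For $0\le x\le1$ set $g(x)=w(\rho\exp((x-2)/n))$, which is finite because $w\preccurlyeq P$. For $x<y$, split the series $g(x)$ into consecutive ranges of degrees of length $n/s$. Compare each with the same range of $g(y)$, and bound the latter by Lemma~\ref{lem:cut}. This gives
\[
g(x)\le\sum_{j\ge0}\exp(-j(y-x)/s)\,\big(s\,g(y)^{s-1}\big)^{1/s}\le\frac{4s}{y-x}\,g(y)^{1-1/s}.
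\]
By Lemma~\ref{lem:iterate}, $g(0)$ is bounded independently of $n$. Since $d_i\le w_i$ for $i\ge n$, the sum in (3) is at most $\exp(6)\,g(0)$.
\end{proof}

The next three lemmas use the minimal model to control individual deviations.

\begin{lemma}\label{lem:mapping}
Let $Z\subseteq V^*$ be a graded subspace.
\begin{enumerate}
\item If $0<t\le1$ and $Z(t)\le1/8$, then $\overline Z(t)\le1/4$.
\item In $B_Z$, every product of $s$ cycles of positive degree is a boundary.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The differential embeds $V_i/W_i$ in the decomposable part of $(B_Z)_{i-1}$. So the partial sums $x_i=\sum_{j\le i}t^j\dim\overline Z_j$ satisfy $x_i\le1/8+\sum_{q\ge2}x_{i-1}^q$. Induction gives $x_i\le1/4$.

(2) We use a standard construction, see \cite[Sections 6.1 and 7.2]{IFR}. Let $D\to\kk[Y']$ be a surjective quasi-isomorphism of DG algebras, and let $y\in Y'$ be a cycle. Lift $y$ to a cycle of $D$, and adjoin an exterior or divided power variable $x$ that kills the lift. Then $D\langle x\rangle\to\kk[Y']/(y)$ is a surjective quasi-isomorphism.

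Start with $D=B$, and apply this to a homogeneous basis of $\overline Z^\perp$ in order of increasing degree. Each basis element is a cycle modulo the preceding ones. We obtain a surjective quasi-isomorphism $D'=B\langle X'\rangle\to B_Z$. Continuing with a basis of $V/\overline Z^\perp$, we obtain a semifree resolution $D''=D'\langle X''\rangle$ of $\kk$ over $B$.

The basis of $D''$ over $B$ has generating series $P(t)/(1+t)^e$, which is that of $\Tor^B(\kk,\kk)$. Therefore $\partial D''\subseteq B_{>0}D''$. A cycle of positive degree in $D'$ is a boundary in $D''$, so it lies in $B_{>0}D''\cap D'=B_{>0}D'$.

The DG ideal $J'=B_{>e}+\partial B_{e+1}$ is acyclic and contains $(B_{>0})^s$. Thus a product of $s$ such cycles lies in the acyclic complex $J'D'\cong J'\otimes_BD'$, and is a boundary. Finally, every cycle of $B_Z$ lifts to a cycle of $D'$.
\end{proof}

Given integers $n_1,n_2,\dots$ and a finite set $I$ of indices, we write $n_I=\sum_{r\in I}n_r$. If $n_1\geq1$ and $n_{r+1}\ge2n_r$ for all $r$, then the numbers $n_I$ are distinct, and $n_r\le n_I<2n_r$ for $r=\max I$.

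\begin{lemma}\label{lem:spikes}
One has $\lambda_n\to0$.
\end{lemma}

\begin{proof}
Set $\nu_n=\rho^n\dim V_n=\gamma\lambda_{n+1}$. Suppose that $\nu_n\ge\kappa>0$ for infinitely many $n$. We may assume $\kappa\le1/(8s)$.

Let $Z$ be concentrated in degrees at most $m$, with $Z(\rho)\le1/16$. Choose $t\in(\rho,1]$ with $(t/\rho)^m\le2$. Lemma~\ref{lem:mapping}(1) gives $\rho^n\dim\overline Z_n\le(\rho/t)^n$, and this is at most $\kappa/2$ once $n\ge\varphi(m)$, where $\varphi(m)$ does not depend on $Z$. We may take $\varphi$ increasing, with $\varphi(m)\ge2m$. Choose an infinite sequence with
\[
\nu_{n_r}\ge\kappa,\qquad\rho^{n_1}\le\kappa/4,\qquad n_{r+1}\ge\varphi(n_r).
\]
Call a set $I$ of indices \emph{heavy} if $|I|\ge2$ and $\nu_{n_I+1}\ge c_0$, where $c_0=\rho(\kappa/8)^s$. We claim that every set $S$ of $s$ indices contains a heavy set.

For $r\in S$, in increasing order, choose a subspace $Z^r\subseteq V^*_{n_r}$ with $\kappa/4\le\rho^{n_r}\dim Z^r\le\kappa/2$ that meets $\overline{Z'}$ trivially, where $Z'$ is the sum of the subspaces already chosen. This is possible by the preceding paragraph. Set $Z=\bigoplus_{r\in S}Z^r$. Since $Z^r\cap W_{n_r}^\perp=0$, there is a subspace $L_r\subseteq W_{n_r}$ that pairs perfectly with $Z^r$. It embeds in $V/\overline Z^\perp$, and it consists of cycles of $B_Z$.

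Extend bases of the $L_r$ to a homogeneous basis of $V/\overline Z^\perp$. Let $p$ be the projection of $B_Z$ onto $\prod_{r\in S}L_r$ determined by the monomial basis. By Lemma~\ref{lem:mapping}(2), the map $p\partial$ is surjective.

By the Leibniz rule, a monomial not killed by $p\partial$ has the form $y\prod_{r\in S\setminus I}y_r$ for some $I\subseteq S$, where $y_r\in L_r$ and $y$ is a basis element whose differential involves a monomial in $\prod_{r\in I}L_r$. Then $|y|=n_I+1$, and $|I|\ge2$ because the differential is decomposable. Therefore
\[
\prod_{r\in S}\dim Z^r\le\sum_{I\subseteq S,\ |I|\ge2}\dim V_{n_I+1}\prod_{r\in S\setminus I}\dim Z^r.
\]
Multiplying by $\rho^{n_S}$ gives $(\kappa/4)^s\le\gamma\sum_I\nu_{n_I+1}$. There are fewer than $2^s$ terms, so the claim follows.

By Lemma~\ref{lem:bounds}(3), at most $C/c_0$ heavy sets have a given largest element. Counting the $s$-element subsets of $\{1,\dots,N\}$, we get
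\[
\binom Ns\le\frac{CN}{c_0}\binom{N-2}{s-2},
\]
which is false for large $N$.
\end{proof}

\begin{lemma}\label{lem:next}
There are constants $C_1,C_2>0$ such that $\lambda_n\le C_1\lambda_{n+1}+C_2\rho^{n/2}$ for all $n\ge1$.
\end{lemma}

\begin{proof}
Let $\Gamma_n\subseteq V_n^*$ consist of the restrictions $\theta|_{V_n}\colon V_n\to B_0=\kk$ of the chain derivations $\theta\colon B\to B$ of degree $-n$. Let $\ell$ be the length of $R/\m^s$. It suffices to prove
\[
\dim\Gamma_n\ge\dim V_n-\ell\dim V_{n+1}\quad\text{for }n\ge1,\qquad\text{and}\qquad\dim\Gamma_n\le\gamma^{n/2}\quad\text{for }n\gg0.
\]

For a DG $Q[Y]$-module $L$, let $\Der(L)$ be the complex of $Q$-linear derivations $Q[Y]\to L$. This functor preserves quasi-isomorphisms, because it is represented by the semifree module of differentials. By minimality, $\Der(\kk)$ is $V^*$ with zero differential. Also, $\Der(B)$ is the complex of $\kk$-linear derivations of $B$. Thus $\Gamma_n$ is the image of $\HH_{-n}(\Der(B))$ in $V_n^*$.

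The inclusion $R/\m^s\to K/J$ in degree zero and the maps \eqref{eq:zigzag} are $Q[Y]$-linear and compatible with the maps to $\kk$. Hence $\Gamma_n$ contains the image of the cycles of degree $-n$ in $\Der(R/\m^s)$. These cycles form the kernel of an $R$-linear map
\[
(R/\m^s)^{Y_n}\longrightarrow(R/\m^s)^{Y_{n+1}}.
\]
This kernel has length at least $\ell\dim V_n-\ell\dim V_{n+1}$, while $(\m/\m^s)^{Y_n}$ has length $(\ell-1)\dim V_n$. The first inequality follows.

Suppose that $\dim\Gamma_n>\gamma^{n/2}$ for infinitely many $n$. We choose such degrees $n_1,\dots,n_s$, with $2^s\rho^{n_1/2}\le1/8$ and $n_{r+1}\ge2n_r$, together with chain derivations $\theta_r$ of degree $-n_r$. For a nonempty set $I=\{i_1<\dots<i_q\}$, write $z_I\in V^*_{n_I}$ for the restriction of $\theta_{i_1}\cdots\theta_{i_q}$.

Assume that $\theta_1,\dots,\theta_{r-1}$ have been chosen, and let $Z'$ be spanned by the $z_I$ with $\max I<r$. Lemma~\ref{lem:mapping}(1) with $t=\rho^{1/2}$ gives $\dim\overline{Z'}_{n_r}\le\gamma^{n_r/2}$. So we can choose $\theta_r$ with $z_{\{r\}}\notin\overline{Z'}$.

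Let $Z$ be spanned by all the $z_I$. By construction $z_{\{r\}}\notin W_{n_r}^\perp$, so there is $y_r\in W_{n_r}$ with $z_{\{r\}}(y_r)=1$. It is a cycle in $B_Z$.

Let $\Lambda$ be the tensor product of the graded algebras $\kk[\omega_r]/(\omega_r^2)$ with $|\omega_r|=n_r$, and give it the zero differential. Each $1+\omega_r\theta_r$ is an automorphism of the DG $\Lambda$-algebra $\Lambda\otimes_\kk B$. Composing these automorphisms with the augmentation of $B$ gives a morphism of DG algebras $\phi\colon B\to\Lambda$ with
\[
\phi(y)=\sum_I\pm z_I(y)\prod_{r\in I}\omega_r\qquad\text{for }y\in V.
\]
It factors through $B_Z$, and $\phi(y_r)=\omega_r$ because the $n_I$ are distinct. Thus $\phi(y_1\cdots y_s)\ne0$. But $y_1\cdots y_s$ is a boundary in $B_Z$ by Lemma~\ref{lem:mapping}(2), a contradiction.
\end{proof}

We can now answer Avramov's question for the residue field.

\begin{theorem}\label{thm:ratio}
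If $R$ is any local ring that is not regular, then $\beta_{n+1}(\kk)/\beta_n(\kk)\to\curv\kk$.
\end{theorem}

\begin{proof}
If $R$ is a complete intersection of codimension $c\geq1$, then $P(t)=(1+t)^{e-c}/(1-t)^c$ and the limit is $1$. Assume that $R$ is not a complete intersection. We must prove that $u_n-u_{n-1}=o(u_n)$.

Set $\lambda(t)=\sum_{i\ge1}\lambda_it^i$ and $v(t)=\sum v_nt^n=\exp\lambda(t)$. Taking logarithms in \eqref{eq:product} shows that
\[
\sum u_nt^n=H(t)v(t),
\]
where $H$ is holomorphic and has no zeros for $|t|<\gamma^{1/2}$. So the coefficients of $H$, $1/H$ and $tH'/H$ decay exponentially. By Lemma~\ref{lem:bounds}(2),
\begin{equation}\label{eq:renewal}
v_n\le Cu_n\qquad\text{and}\qquad\sum_{i=1}^ni\lambda_iu_{n-i}=nu_n+O(u_n).
\end{equation}
Since $\limsup u_j^{1/j}=1$, parts (1) and (2) of that lemma also give, for each $\kappa>0$, a constant $C_\kappa$ with
\begin{equation}\label{eq:tempered}
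v_{n+j}\le C_\kappa\exp(\kappa|j|)\,u_n\qquad\text{for all }n\ge0\text{ and }j\in\mathbb Z.
\end{equation}

With the constants of Lemma~\ref{lem:next}, set
\[
c=\frac1{1+C_1},\qquad g_i=c\max\{\lambda_i-C_2\rho^{i/2},0\},\qquad g(t)=\sum_{i\ge1}g_it^i.
\]
Then $(1+t)g\preccurlyeq\lambda$. Hence the series $T_N=g^N\exp(\lambda-(1+t)g)/N!$ have nonnegative coefficients, and
\[
v=\sum_{N\ge0}(1+t)^NT_N.
\]

We first show that each summand is negligible. Set $\tilde\lambda=\lambda-\frac12(1+t)g$ and
\[
\tilde v=\exp\tilde\lambda=\sum_{N\ge0}2^{-N}(1+t)^NT_N.
\]
One has $0\le\tilde\lambda_i\le(1-c/2)\lambda_i+C\rho^{i/2}$, and $\sigma=\limsup\tilde v_n/u_n$ is finite. Given $\sigma'>\sigma$, choose $m_0$ such that $\tilde v_m\le\sigma'u_m$ for $m>m_0$. Then
\[
n\tilde v_n=\sum_{i=1}^ni\tilde\lambda_i\tilde v_{n-i}\le(1-c/2)\sigma'\sum_{i=1}^ni\lambda_iu_{n-i}+n\sum_{m\le m_0}\lambda_{n-m}\tilde v_m+O(u_n).
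\]
Divide by $nu_n$. Using \eqref{eq:renewal}, Lemma~\ref{lem:spikes} and $u_n\ge1/C$, we obtain $\sigma\le(1-c/2)\sigma'$. Thus $\sigma=0$, and so
\begin{equation}\label{eq:fixedN}
[t^n](1+t)^NT_N=o(u_n)\qquad\text{for each fixed }N.
\end{equation}

Expanding $(1-t)(1+t)^N$ gives
\[
v_n-v_{n-1}=\sum_{N\ge0}\sum_{j=0}^{N+1}\frac{N+1-2j}{N+1}\binom{N+1}j\,[t^{n-j}]T_N.
\]
Fix $\delta>0$. The terms with $|N+1-2j|\le\delta(N+1)$ contribute at most $\delta(v_n+v_{n-1})\le C\delta u_n$ in absolute value. For the other terms, Hoeffding's inequality gives
\[
\binom{N+1}j\le2^{N+1}\exp(-\delta^2(N+1)/2)\le2(N+1)\exp(-\delta^2(N+1)/2)\binom N{\lfloor N/2\rfloor}.
\]
Moreover, \eqref{eq:tempered} with $\kappa=\delta^2/4$ gives
\[
\binom N{\lfloor N/2\rfloor}[t^{n-j}]T_N\le v_{n-j+\lfloor N/2\rfloor}\le C_\kappa\exp(\delta^2(N+1)/4)\,u_n.
\]
So, for a given $N$, these terms contribute at most $2C_\kappa(N+2)^2\exp(-\delta^2(N+1)/4)\,u_n$. This bound is summable in $N$. Hence there is an $N_0$, independent of $n$, such that the terms with $N>N_0$ contribute at most $\delta u_n$. Those with $N\le N_0$ contribute $o(u_n)$ by \eqref{eq:fixedN}. As $\delta$ is arbitrary, $v_n-v_{n-1}=o(u_n)$.

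Finally, $u_n-u_{n-1}=\sum_j([t^j]H)(v_{n-j}-v_{n-j-1})$. This is $o(u_n)$ by Lemma~\ref{lem:bounds}(2) and dominated convergence.
\end{proof}

The next lemma plays the role that \cite[Lemma 3.2]{Ferraro} plays for Gorenstein dimension.

\begin{lemma}\label{lem:density}
Let $I$ be a graded left or right ideal of $\E$. The limit $\delta(I)=\lim_{t\to\rho^-}I(t)/P(t)$ exists, and
\[
\liminf_{n\to\infty}\frac{\dim I^n}{b_n}\ge\delta(I).
\]
If $I\ne0$, then $\delta(I)>0$.
\end{lemma}

\begin{proof}
Order the monomials of each degree by length, and then lexicographically by exponent. Let $\mathcal L$ be the set of exponents of leading monomials of nonzero homogeneous elements of $I$. It has $\dim I^n$ elements of degree $n$. By the multiplication rule in Section~2, every admissible sequence that dominates an element of $\mathcal L$ coordinatewise belongs to $\mathcal L$.

For $0<t<1$, choose the $a_i$ independently at random, giving each admissible value $m$ of $a_i$ a probability proportional to $t^{m|\xi_i|}$. For a finite set $S\subseteq\mathcal L$, let $q_S(t)$ be the probability that $a$ dominates an element of $S$.

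By inclusion--exclusion, $q_S$ is a rational function whose denominator is a product of polynomials $1+t^i$. By \eqref{eq:product}, the series $q_SP$ counts the admissible sequences that dominate an element of $S$. Thus $q_SP\preccurlyeq I(t)$, and
\[
I(t)/P(t)=\sup_Sq_S(t)\qquad\text{for }0<t<\rho.
\]
Each $a_i$ increases stochastically with $t$, so $q_S$ is nondecreasing on $(0,1)$. Hence the limit $\delta(I)$ exists and equals $\sup_Sq_S(\rho)$. It is positive when $\mathcal L$ is nonempty. Finally, $[t^n](q_SP)/b_n\to q_S(\rho)$ by Theorem~\ref{thm:ratio} and \eqref{eq:schur}, which gives the inequality.
\end{proof}

\begin{theorem}\label{thm:modules}
For every $R$-module $M$, the sequences $\beta_n(M)/b_n$ and $\mu^n(M)/b_n$ converge to finite limits. If $\varepsilon_M^n\ne0$ for some $n$, then both limits are positive.
\end{theorem}

\begin{proof}
Let $L$ be a complex whose total homology has finite length, and set $P_L(t)=\sum\beta_n(L)t^n$. We prove, by induction on this length, that $\Phi(L)=\lim_{t\to\rho^-}P_L(t)/P(t)$ exists and that $\beta_n(L)/b_n\to\Phi(L)$. The case $\HH(L)=0$ is clear. We use throughout that $b_{n-j}/b_n\to\rho^j$, by Theorem~\ref{thm:ratio}.

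Mapping the lowest nonzero homology module of $L$ onto $\kk$ gives a triangle $L'\to L\to\Sigma^i\kk\to$ in which $\HH(L')$ has smaller length. The image of the connecting map $\Ext_R(L',\kk)\to\E$ is a left ideal $I$, and
\[
\beta_n(L)=\beta_n(L')+b_{n-i}-\dim I^{n-i}-\dim I^{n-i+1}.
\]
By induction and Lemma~\ref{lem:density}, $\Phi(L)$ exists and $\limsup\beta_n(L)/b_n\le\Phi(L)$.

Embedding $\kk$ in the highest nonzero homology module gives a triangle $\Sigma^j\kk\to L\to L''\to$ in which $\HH(L'')$ has smaller length. The kernel of the connecting map $\E\to\Ext_R(L'',\kk)$ is a left ideal $I'$, and
\[
\beta_n(L)=\beta_n(L'')-b_{n-j-1}+\dim(I')^{n-j}+\dim(I')^{n-j-1}.
\]
This time induction and Lemma~\ref{lem:density} give $\liminf\beta_n(L)/b_n\ge\Phi(L)$, which completes the induction.

Now take $L=K\otimes_RM$. Then $P_M(t)=(1+t)^{-e}P_L(t)$, so $\beta_n(M)/b_n$ converges by \eqref{eq:schur}.

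For Bass numbers, apply $\Ext_R(\kk,-)$ to the same triangles. The first has a connecting map with source $\E$. Its kernel is a right ideal, and this gives the lower bound. The second has a connecting map with target $\E$. Its image is a right ideal, and this gives the upper bound. The Bass series of $M$ is $t^e(1+t)^{-e}$ times that of $K\otimes_RM$, so \eqref{eq:schur} applies again.

Suppose that $\varepsilon_M^n(\alpha)\neq0$. As $M/\m M$ is a direct sum of copies of $\kk$, there is a map $\theta\colon M\to\kk$ with $\eta=\theta\alpha\ne0$ in $\E^n$. As in \cite[Theorem 3.5 and Remark 3.6]{Ferraro}, right and left multiplication by $\eta$ factor as
\[
\E^i\xrightarrow{\ \cdot\theta\ }\Ext_R^i(M,\kk)\xrightarrow{\ \cdot\alpha\ }\E^{i+n},\qquad
\E^i\xrightarrow{\ \alpha\cdot\ }\Ext_R^{i+n}(\kk,M)\xrightarrow{\ \theta\cdot\ }\E^{i+n}.
\]
Hence $\beta_i(M)\ge\dim(\E\eta)^{i+n}$ and $\mu^{i+n}(M)\ge\dim(\eta\E)^{i+n}$. By Lemma~\ref{lem:density}, the two limits are at least $\gamma^n\delta(\E\eta)$ and $\delta(\eta\E)$ respectively, and these numbers are positive.
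\end{proof}

\begin{remark}
By Theorems~\ref{thm:ratio} and~\ref{thm:modules}, either $\beta_n(M)=o(b_n)$ or $\beta_{n+1}(M)/\beta_n(M)\to\gamma$. The same alternative holds for Bass numbers. We make no claim about ratios of consecutive terms in the first case.
\end{remark}

We close with the modules listed in the introduction.

\begin{corollary}\label{cor:classes}
Let $M$ be one of the following:
\begin{enumerate}
\item a nonzero quotient of a finite direct sum of syzygies of $\kk$;
\item a nonzero module of the form $\m N$;
\item an integrally closed $\m$-primary ideal.
\end{enumerate}
Then $\beta_{n+1}(M)/\beta_n(M)$ and $\mu^{n+1}(M)/\mu^n(M)$ converge to $\curv\kk>1$.
\end{corollary}

\begin{proof}
It is enough to show that $\varepsilon_M^n\ne0$ for some $n$. By \cite[Lemma 3.7]{Ferraro}, this holds if and only if the $n$th syzygy of $\kk$ admits a map to $M$ whose image is not contained in $\m M$. In case (1) such a map exists by Nakayama's lemma.

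In the other two cases we find an element $x$ of a module containing $M$ with $\m x\subseteq M$ and $\m x\not\subseteq\m M$. Multiplication by $x$ is then the required map $\m\to M$. In case (2), Nakayama's lemma gives such an $x\in N$. In case (3), take $x\in(M:\m)\setminus M$. If $\m x\subseteq\m M$, the determinant trick shows that $x$ is integral over $M$ modulo the square-zero ideal $(0:\m)$. Then $x$ is integral over $M$, which is impossible.
\end{proof}

\end{document}
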